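\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathsf C}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[The Falconer problem below half the dimension]{Algebraic norms, fractal sets, and the Falconer distance problem below half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

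\begin{abstract}
For every even $p\ge4$ we construct norms on $\R^d$, with real analytic and positively curved unit spheres, for which the critical exponent in the Falconer distance problem is $(\frac1p+o(1))d$ as $d\to\infty$. Above this exponent pinned distance sets contain intervals, Falconer's incidence estimate holds, and so does the fractal regular value theorem, for pairs of points and for larger configurations. In high dimensions the Euclidean norm, whose exponent is $\frac d2$, is a smooth limit of norms whose exponent is $o(d)$. In particular, the conjecture of Eswarathasan, Iosevich and Taylor that $\frac{d+1}2$ is sharp for every function with non-vanishing rotational curvature is false. The proof rests on a sumset estimate for polynomial images of fractals, which we obtain from a dimension-free inverse theorem for entropy and from Mann's theorem applied to sets of scales.
\end{abstract}

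\maketitle

\section{Introduction}

A non-degenerate equation lowers the dimension of a manifold by one. Eswarathasan, Iosevich and Taylor \cite{EIT} proved a counterpart of this fact for fractals. If $\phi$ satisfies the Phong--Stein rotational curvature condition and $E\subset\R^d$ is Ahlfors--David regular of dimension $s>\frac{d+1}2$, then
\begin{equation}\label{regular}
\overline{\dim}_{\mathcal M}\{(x,y)\in E\times E:\phi(x,y)=t\}\le 2s-1.
\end{equation}
This is a consequence of the incidence estimate
\begin{equation}\label{incidence}
\mu\times\mu\{(x,y):t\le\phi(x,y)\le t+\delta\}\lesssim\delta
\end{equation}
for $s$-dimensional measures $\mu$. For $\phi(x,y)=|x-y|$, the estimate is due to Falconer \cite{F85}, who deduced that sets of dimension greater than $\frac{d+1}2$ have distance sets of positive length. In the same range these sets contain intervals \cite{MS}, and this holds for every norm with a smooth, positively curved unit sphere \cite{IMT}.

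The exponent $\frac{d+1}2$ in (\ref{incidence}) is sharp for the Euclidean distance when $d=2,3$, and for a norm built from paraboloids in every dimension; see \cite{M85,IS}. It was conjectured in \cite[Section 4.2]{EIT} that it is sharp for every $\phi$ with non-vanishing rotational curvature. For the weaker conclusion that the distance set has positive length one can do better. Guth, Iosevich, Ou and Wang \cite{GIOW} reached $\frac54$ for curved norms in the plane, and OpenAI \cite{OAI} recently proved Falconer's conjecture that the Euclidean threshold is $\frac d2$; see also \cite{BIY}.

The number $2$ in the last exponent is the degree of the polynomial $|x|^2$. For a form of degree $p$ with integer coefficients, Falconer's lattice example gives an obstruction only at $\frac dp$; see M\'ath\'e \cite{Mat}, and the questions about the $l^d$ metric raised in \cite{BIY}. To our knowledge, however, no norm in any dimension was known to have a threshold below $\frac d2$. In this paper we show that the exponent $\frac dp$ is attained asymptotically, both in the distance problem and in (\ref{incidence}).

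\subsection{Algebraic norms}
We call a homogeneous polynomial $F$ of even degree $p$ on $\R^d$ a \emph{strongly convex form} if its Hessian is positive definite away from the origin. For $a\ge0$ let $\|\cdot\|_a$ be the norm with unit ball
\begin{equation}\label{body}
B_a=\{z\in\R^d:a|z|^2+F(z)\le1\}.
\end{equation}
Thus $\|z\|_0=F(z)^{1/p}$. The boundary of $B_a$ is real analytic and has non-vanishing Gaussian curvature. Hence $\phi(x,y)=\|x-y\|_a$ satisfies the Phong--Stein condition at every $t>0$; see \cite[Section 4.1]{EIT}.

We write $\mathcal M_s$ for the set of compactly supported probability measures on $\R^d$ with
$$I_s(\mu)=\iint|x-y|^{-s}\,d\mu(x)\,d\mu(y)<\infty.$$
A compact set $E$ is Ahlfors--David regular of dimension $s$ if it carries a probability measure with $\mu(B(x,r))\approx r^s$ for $x\in E$ and $0<r\le1$.

\subsection{Main results}
Everything follows from one oscillatory integral estimate.

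\begin{theorem}\label{main}
Let $p\ge4$ be even and let $\frac1p<\alpha<1$. There are $c>0$ and $d_0>3/c$, depending only on $p$ and $\alpha$, such that for each $d\ge d_0$ there is a strongly convex form $F$ of degree $p$ on $\R^d$, with integer coefficients, with the following property. For all $\mu,\nu\in\mathcal M_{\alpha d}$ and all $\lambda\in\R$,
\begin{equation}\label{decay}
\left|\iint e^{i\lambda(a|x-y|^2+F(x-y))}f(x)g(y)\,d\mu(x)\,d\nu(y)\right|\lesssim(1+|\lambda|)^{-cd}\|f\|_\infty\|g\|_\infty .
\end{equation}
The implicit constant depends on $F,\mu,\nu$ and is uniform for $a$ in bounded sets.
\end{theorem}

In the next two theorems $\alpha$, $c$, $d$ and $F$ are as in Theorem \ref{main}, and $a\ge0$ is arbitrary.

\begin{theorem}\label{config}
Let $\Gamma$ be a simple graph on $\{1,\dots,n\}$ with $m$ edges, $1\le m<cd$, and put
$$\vec\phi(x^1,\dots,x^n)=\big(\|x^i-x^j\|_a\big)_{ij\in\Gamma}.$$
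If $\mu_1,\dots,\mu_n\in\mathcal M_{\alpha d}$, then the image of $\mu_1\times\dots\times\mu_n$ under $\vec\phi$ has a continuous density on $(0,\infty)^m$. If $E_1,\dots,E_n$ are Ahlfors--David regular of dimensions $s_i>\alpha d$, then for every $t\in(0,\infty)^m$ the set
$$\{x\in E_1\times\dots\times E_n:\vec\phi(x)=t\}$$
is empty or has upper Minkowski dimension at most $s_1+\dots+s_n-m$.
\end{theorem}

\begin{remark}
For a single edge, this says that (\ref{regular}) and (\ref{incidence}) hold for $s>\alpha d$. Since $\alpha$ can be arbitrarily small, the conjecture of \cite{EIT} fails in all large dimensions, by an unbounded factor. For larger graphs the theorem gives, for these norms, the multi-point inequality asked for in \cite[Section 1.2]{EIT}.
\end{remark}

\subsection{Applications to the Falconer distance problem}
Let
$$\Delta_a(E)=\{\|x-y\|_a:x,y\in E\},\qquad \Delta_a^x(E)=\{\|x-y\|_a:y\in E\}.$$

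\begin{theorem}\label{falconer}
Let $E\subset\R^d$ be compact with $\dim_{\mathcal H}(E)>\alpha d$. Then $\Delta_a^x(E)$ contains an interval for every $x\in\R^d$ outside a set of Hausdorff dimension at most $\alpha d$. In particular this holds for some $x\in E$, and $\Delta_a(E)$ contains an interval.
\end{theorem}

\begin{corollary}\label{unstable}
Let $\varepsilon>0$ and let $d$ be sufficiently large. The Euclidean norm is a limit in $C^\infty(S^{d-1})$ of norms, with real analytic and positively curved unit spheres, for each of which every compact set of dimension greater than $\varepsilon d$ determines an interval of distances.
\end{corollary}

In the discrete setting, Alon, Buci\'c and Sauermann \cite{ABS} showed by unrelated methods that typical norms have few unit distances and many distinct distances.

\subsection{Sharpness of results}
The lower bound comes from Falconer's construction; compare \cite{Mat}.

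\begin{theorem}\label{sharp}
Let $F$ be any strongly convex form of degree $p$ with integer coefficients. For every $s<\frac dp$ there is a compact set $E$ with $\dim_{\mathcal H}(E)\ge s$ such that $\Delta_0(E)$ has Lebesgue measure zero.
\end{theorem}

The critical exponent of the norm $F^{1/p}$ from Theorem \ref{main} therefore lies between $\frac dp$ and $\alpha d$. This is so whether one asks for positive measure, for intervals, for pinned intervals, or for (\ref{incidence}) locally uniformly in $t>0$. Letting $\alpha$ decrease slowly to $\frac1p$ as $d$ grows, we obtain norms for which all four exponents equal $(\frac1p+o(1))d$.

\subsection{Organization}
Theorem \ref{main} is proved in Section \ref{mainsection}. We write $p=2k$ and choose $F$ so that, apart from terms of small rank, $F(x-y)$ is a non-degenerate pairing of $\Phi(x)$ and $\Phi(y)$. Here $\Phi:\R^d\to\R^D$ has degree $k$ and $D=O(d)$. As in Vinogradov's method and in Bourgain's extractor \cite{B05}, it then suffices to show that a bounded convolution power of $\Phi_*\mu$ has dimension greater than $\frac D2$. A measure of dimension $\alpha d$ branches on a set $S$ of logarithmic scales of density $\alpha$. We show that an approximate group containing its image is nearly $D$-dimensional at most scales of the $k$-fold sumset of $S$, which has density at least $k\alpha>\frac12$. For earlier results on convolution powers of measures on curves, see \cite{OPP,AO}. What we need here is that the number of convolutions does not depend on $d$.

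The geometric consequences are derived in Section \ref{consequences}, and sharpness is discussed in Section \ref{sharpsection}.

\section{Proof of the main result}\label{mainsection}

Throughout, $p=2k$. Let $V_r$ be the space of symmetric tensors in $(\R^q)^{\otimes r}$, with the induced inner product. The product $bb'$ is the symmetrization of $b\otimes b'$. It is commutative and associative, and $|bb'|\le|b||b'|$. We have
$$q^r/r!\le\dim V_r\le q^r,\qquad \dim V_{k-1}\le\tfrac kq\dim V_k.$$
Tuples of tensors are multiplied componentwise. Given linear maps $L_1,\dots,L_N:\R^d\to\R^q$, put
\begin{equation}\label{defF}
Lx=(L_jx)_{j\le N},\qquad \Phi(x)=(Lx)^k\in V:=V_k^N,\qquad F(x)=\sum_{j=1}^N|L_jx|^{2k}.
\end{equation}
We identify $V$ isometrically with $\R^D$, where $D=N\dim V_k$, and write $\lfloor\cdot\rfloor$ for the coordinatewise integer part. The order on symmetric matrices is denoted by $\preceq$.

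\subsection{Reduction to a sumset estimate}

\begin{proposition}\label{key}
Let $k\ge2$, $0<\alpha\le\frac1k$, $0<\varepsilon<k\alpha$ and $q_0\ge1$. There are integers $q\ge q_0$, $R\ge2$, $d_0$ and a number $\eta>0$ with the following property. For each $d\ge d_0$ there are rational $q\times d$ matrices $L_1,\dots,L_N$, $N=Rd$, any $d$ of whose rows are linearly independent, such that for every $\rho$ and all sufficiently large $\lambda$ the following holds.

Suppose that a probability measure $\mu$ on a Borel set $E\subset B(0,\rho)$ and a non-empty set $A\subset\Z^D\cap B(0,\rho\lambda)$ satisfy
\begin{gather}
\mu(B(x,r))\le\lambda^{\eta d}r^{\alpha d}\quad\text{for all }x\text{ and }r,\label{frostman}\\
|A+A|\le\lambda^{\eta d}|A|,\qquad |A+\lfloor\lambda\Phi(E)\rfloor|\le\lambda^{\eta d}|A|.\label{doubling}
\end{gather}
Then $|A|\ge\lambda^{(k\alpha-\varepsilon)D}$.
\end{proposition}

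Note that $\eta$ and $D/d$ do not depend on $d$. We first deduce Theorem \ref{main}, beginning with a flattening argument in the manner of Bourgain and Gamburd \cite{BG}.

\begin{lemma}\label{flatten}
In the setting of Proposition \ref{key} there is an integer $m$, independent of $d$, with the following property. Let $X_i,X_i'$ be independent with law $\mu\in\mathcal M_{\alpha d}$, let $\Sigma=\sum_{i\le m}(\Phi(X_i)-\Phi(X_i'))$, and let $\Sigma_1$ be an independent copy of $\Sigma$. Then
$$\PP(|\Sigma-\Sigma_1|\le\lambda^{-1})\lesssim\lambda^{-(k\alpha-2\varepsilon)D}\qquad(\lambda\ge1).$$
\end{lemma}

\begin{proof}
We use the weighted Balog--Szemer\'edi--Gowers theorem \cite[Section 1.4]{Tao}. It gives an absolute constant $C$ such that, if $\sigma$ is a finitely supported symmetric probability measure on an abelian group and $\|\sigma*\sigma\|_2\ge K^{-1}\|\sigma\|_2$ with $K\ge2$, then for some finite set $H$ and some $z$,
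$$|H+H|\le K^C|H|,\qquad |H|\le K^C\|\sigma\|_2^{-2},\qquad\sigma(z+H)\ge K^{-C}.$$

Choose $\theta>0$, independent of $d$, with $4C\theta D\le\eta d$ and $C\theta\le\varepsilon$. Let $\lambda$ be large and put $K=\lambda^{\theta D}$, $i_0=\lceil1/\theta\rceil$ and $m=2^{i_0}$. Let $\sigma_0$ be the law of $\lfloor\lambda\Phi(X_1)\rfloor-\lfloor\lambda\Phi(X_1')\rfloor$, and let $\sigma_{i+1}=\sigma_i*\sigma_i$. Since $\|\sigma_{i_0}\|_2\gtrsim\lambda^{-D/2}$ and $K^{i_0}\ge\lambda^D$, the theorem applies to some $\sigma_i$ with $i<i_0$.

Put $A=(z+H)\cap\operatorname{supp}\sigma_i$. By Cauchy--Schwarz, $|A|\ge K^{-3C}|H|$. The law of $\lfloor\lambda\Phi(X_1)\rfloor$ is a convolution factor of $\sigma_i$, so for some $z'$ the set
$$\{x\in\operatorname{supp}\mu:\lfloor\lambda\Phi(x)\rfloor\in z'+H\}$$
has measure at least $K^{-C}$. Let $E$ be the part of this set on which $\int|x-y|^{-\alpha d}d\mu(y)\le2K^CI_{\alpha d}(\mu)$. Then $\mu(E)\ge\frac12K^{-C}$, and the normalized restriction of $\mu$ to $E$ gives mass $\lesssim K^{2C}r^{\alpha d}$ to balls of radius $r$. Both sumsets in (\ref{doubling}) have at most $|H+H|\le K^{4C}|A|$ elements. Proposition \ref{key} now yields
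$$\lambda^{(k\alpha-\varepsilon)D}\le|H|\le K^C\|\sigma_i\|_2^{-2}\le\lambda^{\varepsilon D}\|\sigma_{i_0}\|_2^{-2}.$$
If $|\Sigma-\Sigma_1|\le\lambda^{-1}$, then the corresponding sums of integer parts differ by $O(1)$, and this has probability $\lesssim\|\sigma_{i_0}\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\alpha\le\frac1k$. Apply Proposition \ref{key} with $\varepsilon=(2k\alpha-1)/6$ and $q_0=2k^2/\varepsilon$, and define $F$ by (\ref{defF}). Its coefficients are rational, and clearing denominators does not affect (\ref{decay}). Its Hessian at $z$ dominates $p\sum_j|L_jz|^{p-2}L_j^*L_j$. If $z\ne0$, the blocks with $L_jz=0$ contain fewer than $d$ rows in all, so the rows of the other blocks span $\R^d$. Thus $F$ is strongly convex.

On $\R^q$, $|u-v|^{2k}$ is a constant multiple of $\EE\langle h,u-v\rangle^{2k}$, where $h$ is a standard Gaussian vector. Its part of bidegree $(k,k)$ is therefore a non-zero multiple of $\EE\langle h^k,u^k\rangle\langle h^k,v^k\rangle$. This is a non-degenerate pairing of $u^k$ and $v^k$, because $k$-th powers span $V_k$. For $1\le r<k$, the parts of bidegrees $(r,2k-r)$ and $(2k-r,r)$ are each sums of $\dim V_r$ products of a function of $u$ and a function of $v$. The term $a|x-y|^2$ contributes $d$ more products. Hence, up to functions of $x$ alone or $y$ alone, which we absorb in $f$ and $g$, the phase equals $\langle U(x),U'(y)\rangle$. Here
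$$U=(\Phi,\dots),\qquad U'=(Q\Phi,\dots)$$
are polynomial maps into $\R^{D'}$, the matrix $Q$ is invertible, and
$$D'\le D+2kN\dim V_{k-1}\le(1+\varepsilon)D.$$

Let $|f|,|g|\le1$, let $\lambda$ be large and positive, and denote the left side of (\ref{decay}) by $\mathcal K$. Form $\Sigma$ from $(U,\mu)$ and, independently, $\Sigma'$ from $(U',\nu)$, as in Lemma \ref{flatten}. Two applications of H\"older's inequality give
$$\mathcal K^{2m}\le\EE\left|\int e^{i\lambda\langle\Sigma,U'(y)\rangle}d\nu(y)\right|,\qquad \mathcal K^{4m^2}\le\EE\, e^{i\lambda\langle\Sigma,\Sigma'\rangle}.$$
The double large sieve \cite[Section 2]{BI} states that, for independent bounded random vectors in $\R^{D'}$,
$$|\EE\, e^{i\lambda\langle\Sigma,\Sigma'\rangle}|^2\lesssim\lambda^{D'}\,\PP(|\Sigma-\Sigma_1|\le\lambda^{-1})\,\PP(|\Sigma'-\Sigma_1'|\le\lambda^{-1}).$$
We apply Lemma \ref{flatten} to the first $D$ coordinates, with $\lambda$ changed by a constant factor for $\Sigma'$, and obtain
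$$\mathcal K^{8m^2}\lesssim\lambda^{(1+5\varepsilon-2k\alpha)D}=\lambda^{-\varepsilon D}.$$
Negative $\lambda$ are handled by conjugation. This proves (\ref{decay}) with $c=\varepsilon/(8m^2)$.
\end{proof}

The rest of this section is devoted to Proposition \ref{key}.

\subsection{A dimension-free inverse theorem}
Let $Z$ be a bounded random vector in $V$ and $G$ an independent standard Gaussian vector. Given a subspace $W$, let $\Pi$ be the orthogonal projection onto $W^\perp$, and consider the observation $O=\Pi(e^tZ+G)$. Define $H_t(Z;W)$ to be the mutual information of $Z$ and $O$, and put
$$J_t(Z;W)=\EE\,\widehat G\widehat G^*,\qquad\widehat G=\EE[G\mid O].$$
This is the Fisher information matrix of $O$. We omit $W$ when $W=0$. We have $0\preceq J_t(Z;W)\preceq\Pi$ and
\begin{equation}\label{immse}
\Pi-J_t(Z;W)=\EE\Cov(e^t\Pi Z\mid O),\qquad H_T(Z;W)=\int_{-\infty}^T\tr(\Pi-J_t(Z;W))\,dt.
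\end{equation}
The second formula is de Bruijn's identity, in the form given in \cite{GSV}. Moreover, $H_T(Z)$ is within $O_D(1)$ of the Shannon entropy of $\lfloor e^TZ\rfloor$. Indeed, $\lfloor e^TZ+G\rfloor-\lfloor e^TZ\rfloor$ has bounded entropy, and given $\lfloor e^TZ\rfloor$ the vector $e^TZ$ lies in a unit cube.

\begin{lemma}\label{fisher}
Let $Z'$ be an independent copy of $Z$, let $\xi$ be bounded and independent of $Z$, and let $W\subset W'$. Write $J_t=J_t(Z;W)$. Then $J_t(Z;W')\preceq J_t$ and $J_t(Z+\xi;W)\preceq J_t$, and
\begin{align}
\int_0^T\tr(J_t-J_t(Z;W'))\,dt&\le T\dim(W'/W)+H_0(Z),\label{fa}\\
\int_0^T\tr(J_t-J_t(Z+\xi;W))\,dt&\le H_T(Z+\xi)-H_T(Z),\label{fb}\\
\int_0^T\tr(J_t-J_t^2)\,dt&\le4\big(H_T(Z+Z')-H_T(Z)\big).\label{fc}
\end{align}
\end{lemma}

By (\ref{fc}), small doubling forces $J_t$ to be close to a projection at most scales. This is a version of Hochman's inverse theorem \cite{H14,H15} with no dependence on the dimension. Its proof examines near equality in Stam's inequality \cite{Stam}, as in the Fisher information approach to the central limit theorem \cite{JB}.

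\begin{proof}
Observing less can only decrease $\EE\,\widehat G\widehat G^*$, and revealing $\xi$ turns an observation of $Z+\xi$ into one of $Z$. This gives the two matrix inequalities. Inequality (\ref{fa}) follows from (\ref{immse}) and $0\le H_t(Z;W')\le H_t(Z;W)\le H_t(Z)$.

The left side of (\ref{fb}) is at most $H_T(Z+\xi;W)-H_T(Z;W)$. By the chain rule this is the mutual information of $\xi$ and $\Pi(e^T(Z+\xi)+G)$, which does not decrease when $\Pi$ is removed. This proves (\ref{fb}). It also shows that in (\ref{fc}) we may replace $Z$ by $\Pi Z$ and $V$ by $W^\perp$, and so assume that $W=0$.

Fix $t$ and write $J=J_t$. Let $\widehat G=f(e^tZ+G)$ and $h(G)=\EE[\widehat G\mid G]$, and put
$$\delta_1=\tr(J-J_t(Z+Z')),\qquad\delta_2=\tr(J-J_{t-\log\sqrt2}(Z+Z')).$$
Since $\EE\,\widehat GG^*=J$,
\begin{equation}\label{pyth}
\tr(J-J^2)=\EE|\widehat G-JG|^2=\EE|\widehat G-h(G)|^2+\EE|h(G)-JG|^2.
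\end{equation}
The vectors $f(e^tZ+G)$ and $f(e^tZ'+G)$ both have mean square distance $\delta_1$ from $\EE[G\mid e^t(Z+Z')+G]$. Given $G$ they are independent and identically distributed. Hence $2\EE|\widehat G-h(G)|^2\le4\delta_1$.

Now let $G'$ be an independent copy of $G$, and let $G^+=(G+G')/\sqrt2$. The vector
$$2^{-1/2}\big(f(e^tZ+G)+f(e^tZ'+G')\big)=\EE[G^+\mid e^tZ+G,\ e^tZ'+G']$$
has covariance $J$. It therefore has mean square distance $\delta_2$ from $\EE[G^+\mid e^t(Z+Z')/\sqrt2+G^+]$. Averaging over $Z$ and $Z'$, we see that $(h(G)+h(G'))/\sqrt2$ has mean square distance at most $\delta_2$ from a function of $G^+$. Let $h=\sum_{i\ge1}h_i$ be the Hermite expansion, so that $h_1(G)=JG$. Since $\EE[h_i(G)\mid G^+]=2^{-i/2}h_i(G^+)$, we get
$$\delta_2\ge\sum_{i\ge1}(1-2^{1-i})\EE|h_i(G)|^2\ge\tfrac12\EE|h(G)-JG|^2.$$
Thus (\ref{pyth}) is at most $2\delta_1+2\delta_2$. Both $\delta_i$ are non-negative, and by (\ref{immse}) each has integral at most $H_T(Z+Z')-H_T(Z)$ over $(-\infty,T]$.
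\end{proof}

\subsection{The choice of the matrices}

\begin{lemma}\label{matrices}
There is an absolute constant $C_0$ with the following property. Given $q$ and $R$, for all large $d$ there are rational $q\times d$ matrices $L_1,\dots,L_N$, $N=Rd$, any $d$ of whose rows are independent, such that $\|L_j\|_{\HS}\le2$, $\|L\|^2\le9R$, and for every $d\times d$ matrix $0\preceq P\preceq I$,
\begin{equation}\label{fourth}
\sum_{j,j'}\|\mathcal E_{jj'}(P)\|_{\HS}^4\le C_0d,\qquad\text{where }\ \mathcal E_{jj'}(P)=L_jPL_{j'}^*-\delta_{jj'}\frac{\tr P}{qd}I.
\end{equation}
\end{lemma}

\begin{proof}
Put $K=qR$, $\theta_0=K^{-3/2}/10$ and $K_1=100K^2/\theta_0^2$. Let $\mathsf L=\sqrt q\,L$ be a $Kd\times d$ matrix with independent $N(0,1/d)$ entries. With probability tending to one as $d\to\infty$, we have $\|\mathsf L\|<3\sqrt K$ and all rows have length less than $2$.

Consider the symmetric $Kd\times Kd$ matrices $\Xi$ with entries in $\{0,\pm1\}$ and at most $K_1$ non-zero entries in each row. There are $\exp(O_K(d\log d))$ of them, and each has $\|\Xi\|\le K_1$. Let
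$$f_\Xi(\mathsf L)=\|\mathsf L^*\Xi\mathsf L-d^{-1}(\tr\Xi)I\|_{\HS}.$$
Diagonalizing $\Xi$ and using rotation invariance, we find that $\EE f_\Xi^2=(1+\frac1d)\|\Xi\|_{\HS}^2$. On the set $\{\|\mathsf L\|\le3\sqrt K\}$ the function $f_\Xi$ is $6\sqrt KK_1$-Lipschitz in the Hilbert--Schmidt norm. Extend it from this set with the same constant. For large $d$ the extension has median at most $3\|\Xi\|_{\HS}$. By Gaussian concentration it exceeds its median by $\sqrt d$ or more with probability at most $\exp(-c_Kd^2)$. Hence, with probability tending to one,
\begin{equation}\label{union}
f_\Xi(\mathsf L)<3\|\Xi\|_{\HS}+\sqrt d\qquad\text{for all such }\Xi.
\end{equation}
All these conditions are open, as is the almost sure independence of any $d$ rows. So they hold for some rational $L$.

Let $w=\mathsf LP\mathsf L^*-d^{-1}(\tr P)I$. Its entries are at most $5$ in absolute value and its rows have length at most $10K$. The entries with $|w_{ii'}|\le\theta_0$ thus contribute at most $\theta_0^2\cdot100K^2\cdot Kd=d$ to $\sum w_{ii'}^4$. For $\theta_0\le\theta\le5$, let $n_\theta$ be the number of entries with $|w_{ii'}|>\theta$, and let $\Xi$ consist of their signs, with zeros elsewhere. Then (\ref{union}) applies, and
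$$\theta n_\theta\le\tr(\Xi w)\le\|P\|_{\HS}f_\Xi(\mathsf L)\le3\sqrt{dn_\theta}+d.$$
Hence $n_\theta\le36d\theta^{-2}$. Integrating in $\theta$ gives $\sum w_{ii'}^4\le C_0d$. By Cauchy--Schwarz in each block, the sum in (\ref{fourth}) is at most $q^{-2}\sum w_{ii'}^4$.
\end{proof}

We fix such matrices. Let $0\preceq J\preceq I$ act on $V=V_k^N$, with diagonal blocks $J^{(j)}$. For $b\in V_r^N$ define
$$\psi(J,b)=\frac1N\sum_j\EE\langle J^{(j)}(b_jh),b_jh\rangle,\qquad [b]=\Big(\frac1N\sum_j|b_j|^4\Big)^{1/2},$$
where $h\in V_{k-r}$ is a product of $k-r$ independent $N(0,I/q)$ vectors in $\R^q$. Then $\EE hh^*=q^{r-k}I$ and $\EE|h|^2\le1$. So the $j$-th term of $\psi$ is at most $|b_j|^2\min(1,q^{r-k}\tr J^{(j)})$, and
\begin{equation}\label{psi}
\psi(J,b)\le[b]\Big(\frac{\tr J}{Nq^{k-r}}\Big)^{1/2},\qquad\psi(J,1)=\frac{\tr J}{Nq^k}\ge\frac{\tr J}{k!\,D}.
\end{equation}

\begin{lemma}\label{spread}
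Let $u,u'$ be independent square integrable random vectors in $\R^d$ with $\EE uu^*\succeq P$ and $\EE u'u'^*\succeq P'$, where $0\preceq P,P'\preceq I$. With an absolute constant $C$, for $b\in V_r^N$ and $r<k$,
\begin{equation}\label{linear}
\EE\,\psi(J,b\cdot Lu)\ge\frac{\tr P}d\,\psi(J,b)-CqR^{-1/4}[b].
\end{equation}
If $r=k-2$ and $v=b\cdot Lu\cdot Lu'$, then
\begin{equation}\label{bilinear}
\frac1N\EE\langle Jv,v\rangle\ge\frac{\tr P}d\,\frac{\tr P'}d\,\psi(J,b)-CqR^{-1/4}[b].
\end{equation}
\end{lemma}

\begin{proof}
Both left sides increase with the second moment matrices, so we may assume that these equal $P$ and $P'$. Write $\mathcal E=\mathcal E(P)$ and $\mathcal E'=\mathcal E(P')$.

The $j$-th term on the left of (\ref{linear}) is $\tr(Q_jL_jPL_j^*)$, where $Q_j\succeq0$ and $q^{-1}\tr Q_j$ is the $j$-th term of $\psi(J,b)$. In particular $\|Q_j\|_{\HS}\le q|b_j|^2$. By (\ref{fourth}) the error is at most
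$$\frac qN\sum_j|b_j|^2\|\mathcal E_{jj}\|_{\HS}\le q[b](C_0/R)^{1/4}.$$

For (\ref{bilinear}), let $M_b:(\R^q\otimes\R^q)^N\to V$ be symmetrization followed by multiplication by $b$. Then
$$\|M_b^*JM_b\|_{\HS}\le\|M_b^*M_b\|_{\HS}\le q\sqrt N[b].$$
The second moment matrix of $(L_ju\otimes L_ju')_j$ has blocks $L_jPL_{j'}^*\otimes L_jP'L_{j'}^*$. Its Hilbert--Schmidt distance from $(qd)^{-2}(\tr P)(\tr P')I$ is at most
$$\Big(\sum_{j,j'}\|\mathcal E_{jj'}\|_{\HS}^2\|\mathcal E'_{jj'}\|_{\HS}^2\Big)^{1/2}+\Big(\sum_j\|\mathcal E_{jj}\|_{\HS}^2\Big)^{1/2}+\Big(\sum_j\|\mathcal E'_{jj}\|_{\HS}^2\Big)^{1/2}\le C\sqrt NR^{-1/4}.$$
Pairing with $M_b^*JM_b$, whose trace is $Nq^2\psi(J,b)$, gives the claim.
\end{proof}

\subsection{The set of branching scales}
We need a robust form of Mann's theorem.

\begin{lemma}\label{mann}
Given $k\ge2$, $0<\alpha\le\frac1k$ and $0<\varepsilon<k\alpha$, there is $\kappa\in(0,1)$ with the following property. Suppose that $S,\mathcal B\subset[0,1]$ are measurable, that $|S\cap[0,x]|\ge\alpha x-\kappa$ for $0\le x\le1$, and that $|\mathcal B|\ge1-k\alpha+\varepsilon$. Then
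$$|\{t\in S^k:t_1+\dots+t_k\in\mathcal B\}|\ge\kappa.$$
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\kappa\to0$. Approximate the sets by finite unions of intervals, and then sample on sufficiently fine grids. We obtain $n\to\infty$ and sets $S,\mathcal B\subset\{1,\dots,n\}$ with the following properties:
\begin{itemize}
\item $|S\cap[1,x]|\ge\alpha x-o(n)$ for all $x\le n$, and $S$ is a union of $o(n)$ intervals of integers;
\item $|\mathcal B|\ge(1-k\alpha+\varepsilon-o(1))n$;
\item the relation $t_1+\dots+t_k\in\mathcal B$ has $o(n^k)$ solutions in $S^k$.
\end{itemize}
Green's removal lemma \cite[Theorem 1.5]{Green} says that if $k+1$ subsets of a finite abelian group $\mathcal G$ contain $o(|\mathcal G|^k)$ solutions of $x_0+\dots+x_k=0$, then all solutions can be destroyed by deleting $o(|\mathcal G|)$ elements from each set. Applying it in $\Z/(k+1)n\Z$, we may assume that there are no solutions at all. The first two properties are preserved.

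The set $S'=\{i\in S:i-1\in S\}$ omits only $o(n)$ elements of $S$. Put $\alpha'=\alpha-\varepsilon/(2k)$, and let the integer $x_0\in[0,n]$ minimize $|S'\cap[1,x]|-\alpha'x$. The minimum is at most zero, so $x_0=o(n)$. Also
$$|S'\cap(x_0,x_0+x]|\ge\alpha'x\qquad(1\le x\le n-x_0),$$
and $x=1$ shows that $x_0\in S$. The non-negative elements of $S-x_0$, together with all integers greater than $n-x_0$, thus form a set which contains $0$ and has Schnirelmann density at least $\alpha'$. By Mann's theorem \cite{Mann}, its $k$-fold sumset has Schnirelmann density at least $k\alpha'$. Hence at least $k\alpha'(n-kx_0)=(k\alpha-\frac\varepsilon2-o(1))n$ integers in $[1,n]$ are sums of $k$ elements of $S$. One of them lies in $\mathcal B$, a contradiction.
\end{proof}

From now on $T=\log\lambda$, $0<\eta\le\beta<1$, and $\mu$ is as in Proposition \ref{key}. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $T\to\infty$. They may depend on $d$ and on all other fixed parameters, but not on $\mu$, $A$ or the scales involved. Constants denoted by $C$ do not depend on $d$.

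To describe $\mu$ at different scales we use Eldan's stochastic localization \cite{Eldan}, in the form of \cite{EM}. Let $X$ have law $\mu$, let $\omega$ be an independent Brownian motion in $\R^d$, and put
$$Y_t=X+e^{-2t}\omega(e^{2t}),\quad\cF_t=\sigma(Y_u:u\le t),\quad\bar X_t=\EE[X\mid\cF_t],\quad\sC_t=e^{2t}\Cov(X\mid\cF_t).$$
The conditional law $\mu_t$ of $X$ given $\cF_t$ is proportional to $\exp(-e^{2t}|Y_t-x|^2/2)\,d\mu(x)$. Since $e^t(Y_t-X)$ is a standard Gaussian vector, all moments of $e^t(X-\bar X_t)$ and of $\sC_t$ are $O(1)$. For $t<t'$,
\begin{equation}\label{fresh}
Y_{t,t'}:=\frac{e^{2t'}Y_{t'}-e^{2t}Y_t}{e^{2t'}-e^{2t}}=X+(e^{2t'}-e^{2t})^{-1/2}G_{t,t'},
\end{equation}
where $G_{t,t'}$ is a standard Gaussian vector independent of $(X,\cF_t)$. The law of total variance, and the use of $Y_{t,t'}$ as an estimator of $X$, give respectively
\begin{equation}\label{covariance}
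\EE[\sC_{t'}\mid\cF_t]\preceq e^{2(t'-t)}\sC_t,\qquad\EE[\sC_{t'}\mid\cF_t]\preceq(1-e^{-2(t'-t)})^{-1}I.
\end{equation}
Define $\Lambda$ by $e^{-2\Lambda}=\beta$, and put
$$P_t=(1-\beta)\EE[\sC_{t+\Lambda}\mid\cF_t],\qquad S=\{t\in[0,T]:\tr P_t\ge\beta d\}.$$
Then $0\preceq P_t\preceq I$ and $\sC_t\succeq\beta P_t$. The set $S$ is random, and the event $t\in S$ belongs to $\cF_t$.

\begin{lemma}\label{scales}
With probability $1-o(1)$ we have $|S\cap[0,t]|\ge\alpha t-5\beta T$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
Fix $t$ and let $\iota_t=\log\frac{d\mu_t}{d\mu}(X)$. By (\ref{frostman}),
$$\iota_t\ge\alpha dt-\eta dT-\tfrac12e^{2t}|Y_t-X|^2-O(1).$$
In the time variable $\gamma=e^{2t}$, with $y=\gamma X+\omega(\gamma)$, we have
$$\iota=\langle X,y\rangle-\tfrac\gamma2|X|^2-\log\int e^{\langle x,y\rangle-\gamma|x|^2/2}d\mu(x).$$
It\^o's formula gives $d\iota=\langle X-\bar X,d\omega\rangle+\frac12|X-\bar X|^2d\gamma$. Putting $U_u=e^{2u}|X-\bar X_u|^2$ and using It\^o's isometry, we obtain $\iota_t=\int_0^tU_u\,du+O(\sqrt T)$ in $L^2$.

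Let $\widetilde U_u=U_{u+\Lambda}-(1-\beta)^{-1}\tr P_u$, so that $\EE[\widetilde U_u\mid\cF_u]=0$. For $u'\ge u+\Lambda$, replacing $X$ by $Y_{u'}$ changes $\widetilde U_u$ by $O(e^{u-u'})$ in $L^2$ and makes it $\cF_{u'}$-measurable. Hence $\EE\,\widetilde U_u\widetilde U_{u'}=O(e^{-|u-u'|})$, and $\int_0^t\widetilde U_u\,du=O(\sqrt T)$ in $L^2$. It follows that
$$\int_0^t\tr P_u\,du=(1-\beta)\iota_t+O(\sqrt T)\quad\text{in }L^2.$$
Since $\tr P_u\le(1_S(u)+\beta)d$ and $\eta\le\beta$, we get $|S\cap[0,t]|\ge\alpha t-4\beta T$ with probability $1-o(1)$. Apply this at the multiples of $\beta T$ and use monotonicity in $t$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\kappa$ be given by Lemma \ref{mann} for $k,\alpha,\frac\varepsilon2$, and put $\beta=\kappa/5$. We shall choose $q$, then $R$, then a number $M\ge1$, and then $\eta\le\beta$, all independently of $d$. The matrices are those of Lemma \ref{matrices}.

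Suppose that $|A|<\lambda^{(k\alpha-\varepsilon)D}$, and let $Z$ be uniform on $\lambda^{-1}A$. Then $H_0(Z)=O(1)$. By (\ref{doubling}), for every independent $\xi$ with values in $\Phi(E)$,
\begin{equation}\label{increments}
H_T(Z+Z')-H_T(Z)\le\eta dT+O(1),\qquad H_T(Z+\xi)-H_T(Z)\le\eta dT+O(1).
\end{equation}

Put $\ell=\sqrt T$. Let $\Omega$ be the set of $(t_1,\dots,t_k)$ with $t_1\ge2\ell$, $t_{r+1}\ge t_r+2\ell$ and $\sum t_r\le T$, and write
$$\Av(\cdot)=T^{-k}\int_\Omega\EE(\cdot)\,dt_1\cdots dt_k,\qquad n=t_1+\dots+t_k-\log(2M\,k!).$$
The functional $\Av$ has total mass at most one, and $n\in[0,T]$ when $T$ is large. For $1\le r<k$ let
$$g_r=e^{t_r}(1-e^{-2\ell})^{-1/2}(Y_{t_r+\ell}-Y_{t_r})=e^{t_r}(1-e^{-2\ell})^{1/2}(Y_{t_r,t_r+\ell}-Y_{t_r}).$$
By time inversion of Brownian motion, these are independent standard Gaussian vectors. By (\ref{fresh}),
\begin{equation}\label{gr}
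g_r=e^{t_r}(X-Y_{t_r})+O(e^{-\ell}),\qquad\EE[g_rg_r^*\mid\cF_{t_r}]\succeq\tfrac12\sC_{t_r}\succeq\tfrac\beta2P_{t_r}.
\end{equation}
Here and below, an error $O(e^{-\ell})$ is meant in $L^i$ for every finite $i$.

For $0\le r<k$ define
$$b^{(r)}=Lg_1\cdots Lg_r\in V_r^N,\qquad W_r=\sum_{i=1}^r(LY_{t_i})^i\cdot V_{k-i}^N\subset V,\qquad \mathsf J_r=J_n(Z;W_r).$$
Thus $b^{(0)}=1$, $W_0=0$ and $\mathsf J_0=J_n(Z)$. In the definition of $\mathsf J_r$ the subspace is held fixed, so for $r\ge1$ this is an $\cF_{t_r}$-measurable random matrix. The subspaces $W_r$ do not depend on $t_k$, and $\dim(W_{r+1}/W_r)\le Nq^{k-r-1}$. Since $\|L_j\|_{\HS}\le2$, we have $\EE\big([b^{(r)}]^2\big)\le48^k$. With $\chi_r=\prod_{i>r}1_S(t_i)$, put
$$\mathsf x_r=\Av\big(\chi_r\,\psi(\mathsf J_r,b^{(r)})\big),\qquad \mathsf x_r'=\Av\big(\chi_r\,\psi(\mathsf J_{r+1},b^{(r)})\big)\qquad(0\le r\le k-2).$$
Finally define $\Theta:\R^d\to V$ by $\Theta u=b^{(k-1)}\cdot Lu$, and put
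$$\mathsf y=N^{-1}\Av\tr(\mathsf J_{k-1}\Theta\sC_{t_k}\Theta^*).$$
We shall show that $\mathsf x_0$ is bounded below, that $\mathsf x_0$ is controlled by $\mathsf y$, and that $\mathsf y$ is small. The constant $C$ depends only on $k$, and $C_{q,R}$ depends only on $k,q,R$.

\medskip\noindent\emph{Step 1: a lower bound for $\mathsf x_0$.}
By (\ref{immse}),
$$\int_0^T\tr(I-J_t(Z))\,dt\le\log|A|\le(k\alpha-\varepsilon)DT.$$
So the set $\mathcal B$ of $t\in[0,T]$ with $\tr J_t(Z)\ge\varepsilon D/3$ has measure at least $(1-k\alpha+\frac23\varepsilon)T$. Translate $\mathcal B$ by $\log(2M\,k!)$, intersect it with $[0,T]$, and apply Lemmas \ref{scales} and \ref{mann}. With probability $1-o(1)$, the tuples in $S^k$ with $\sum t_r\le T$ and $n\in\mathcal B$ have measure at least $\kappa T^k$. By symmetry, those in $\Omega$ have measure at least $(\kappa/k!-o(1))T^k$. By (\ref{psi}),
\begin{equation}\label{step1}
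\mathsf x_0\ge\frac{\kappa\varepsilon}{3(k!)^2}-o(1).
\end{equation}

\medskip\noindent\emph{Step 2: enlarging the subspace.}
Integrating first in $t_k$ and using (\ref{fa}), we find that $\Av\tr(\mathsf J_r-\mathsf J_{r+1})\le Nq^{k-r-1}+o(1)$. Apply (\ref{psi}) to $\mathsf J_r-\mathsf J_{r+1}$ and use Cauchy--Schwarz. This gives
\begin{equation}\label{step2}
\mathsf x_r\le\mathsf x_r'+Cq^{-1/2}+o(1)\qquad(0\le r\le k-2).
\end{equation}

\medskip\noindent\emph{Step 3: inserting a factor.}
For a bounded random scalar or matrix $\Xi$, the function $t\mapsto\EE\|\EE[\Xi\mid\cF_t]\|_{\HS}^2$ is non-decreasing, and martingale increments are orthogonal. Hence
\begin{equation}\label{martingale}
\int_0^T\EE\big\|\EE[\Xi\mid\cF_{t+\ell}]-\EE[\Xi\mid\cF_t]\big\|_{\HS}^2\,dt\le\ell\,\EE\|\Xi\|_{\HS}^2=o(T).
\end{equation}
Suppose that $\Xi$ does not depend on $t_r$, and that inside $\Av$ it is paired with an $\cF_{t_r+\ell}$-measurable quantity which is $O(1)$ in $L^2$. By (\ref{martingale}) we may then replace $\Xi$ by $\EE[\Xi\mid\cF_{t_r}]$, at a cost $o(1)$.

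Let $1\le r\le k-2$. We make this replacement for $\Xi=\chi_r$ in $\mathsf x_r$. We then condition on $\cF_{t_r}$, which fixes $\mathsf J_r$ and $b^{(r-1)}$, and apply (\ref{linear}) with $u=g_r$ and $P=\frac\beta2P_{t_r}$. Since $\tr P\ge\frac12\beta^2d\,1_S(t_r)$, we obtain
\begin{equation}\label{step3}
\tfrac12\beta^2\mathsf x'_{r-1}\le\mathsf x_r+CqR^{-1/4}+o(1)\qquad(1\le r\le k-2).
\end{equation}

In $\mathsf y$ we use $\sC_{t_k}\succeq\Xi:=\beta1_S(t_k)P_{t_k}$, and replace $\Xi$ by $P'=\EE[\Xi\mid\cF_{t_{k-1}}]$. Then $0\preceq P'\preceq I$ and $\tr P'\ge\beta^2d\,\PP(t_k\in S\mid\cF_{t_{k-1}})$. Condition on $\cF_{t_{k-1}}$ and apply (\ref{bilinear}), with $u=g_{k-1}$, $P=\frac\beta2P_{t_{k-1}}$, and an auxiliary vector $u'$ whose second moment matrix is $P'$. This gives
\begin{equation}\label{step3b}
\tfrac12\beta^4\mathsf x'_{k-2}\le\mathsf y+CqR^{-1/4}+o(1).
\end{equation}

\medskip\noindent\emph{Step 4: the leading term of $\Phi$ modulo $W_{k-1}$.}
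Put $\tau=t_{k-1}+\ell$ and $G_*=G_{\tau,t_k}$. Let $z_r=Y_{t_r}$ for $r<k$, and let $z_k=Y_{\tau,t_k}$. For $\theta_2,\dots,\theta_k\in[0,1]$ define $x_k=X$ and $x_{r-1}=z_r+\theta_r(x_r-z_r)$. Then $Lx_1=Lz_1+L(x_1-z_1)$, and for $r\ge2$,
$$(Lx_r)^r=(Lz_r)^r+r\int_0^1(Lx_{r-1})^{r-1}\cdot L(x_r-z_r)\,d\theta_r.$$
Iterating, we arrive at the Abel--Goncharov remainder formula
$$\Phi(X)-\Phi(z_k)\equiv k!\int_{[0,1]^{k-1}}\prod_{r=1}^kL(x_r-z_r)\,d\theta\pmod{W_{k-1}},$$
because each omitted term lies in $(Lz_r)^r\cdot V_{k-r}^N$ for some $r<k$.

For $r<k$ the point $x_r$ is in the convex hull of $z_{r+1},\dots,z_k,X$. So (\ref{gr}) gives $e^{t_r}(x_r-z_r)=g_r+O(e^{-\ell})$. Also $e^{t_k}(x_k-z_k)=-G_*+O(e^{-\ell})$, by (\ref{fresh}). Consequently
\begin{equation}\label{leading}
e^n\big(\Phi(X)-\Phi(z_k)\big)\equiv-(2M)^{-1}\Theta G_*+O(e^{-\ell})\pmod{W_{k-1}}.
\end{equation}

\medskip\noindent\emph{Step 5: an upper bound for $\mathsf y$.}
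The matrices $\mathsf J_{k-1}$ and $\Theta$ are $\cF_\tau$-measurable. We may therefore replace $\sC_{t_k}$ in $\mathsf y$ by $\bar\sC=\EE[\sC_{t_k}\mid\cF_\tau]$, and $\bar\sC\preceq2I$ by (\ref{covariance}).

We first remove the large singular values of $\Theta$. Since $\|L\|^2\le9R$,
$$\sigma:=\|\Theta\Theta^*\|_{\HS}^2\le81R^2qN[b^{(k-1)}]^2,\qquad\text{so }\ \EE\sigma\le C_{q,R}N.$$
Let $W'$ be spanned by $W_{k-1}$ and the eigenvectors of $\Theta\Theta^*$ with eigenvalue greater than $M^2$. Let $\Pi'$ be the projection onto $W'^\perp$, and put
$$J'=J_n(Z;W'),\qquad\Theta_0=(2M)^{-1}\Pi'\Theta.$$
Then $\|\Theta_0\|\le\frac12$ and $\dim(W'/W_{k-1})\le\sigma M^{-4}$. The subspace $W'$ is $\cF_\tau$-measurable and does not depend on $t_k$. By Cauchy--Schwarz and (\ref{fa}),
\begin{equation}\label{truncate}
\begin{split}
\Av\tr\big((\mathsf J_{k-1}-J')\Theta\bar\sC\Theta^*\big)&\le2(\Av\sigma)^{1/2}\big(\Av\tr(\mathsf J_{k-1}-J')\big)^{1/2}\\
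&\le C_{q,R}NM^{-2}+o(1).
\end{split}
\end{equation}

Given $\cF_\tau$, let $\xi$ be independent of $Z$, with law $\Phi_*\mu_\tau$. We claim that
\begin{equation}\label{claim}
\Theta_0\bar\sC\Theta_0^*\preceq\Pi'-J_n(\xi;W')+o(1),
\end{equation}
where the error is a matrix whose expected norm is $o(1)$. The reason is that an observation of $\Pi'\Phi(X)$ at scale $e^{-n}$ can be simulated from $\cF_{t_k}$.

To see this, let $G'$ be a standard Gaussian vector in $V$, independent of everything else, and put
$$G=\Theta_0G_*+(I-\Theta_0\Theta_0^*)^{1/2}G',\qquad O=\Pi'(e^n\Phi(X)+G).$$
Given $X$ and $\cF_\tau$, the vector $G$ is standard Gaussian. By (\ref{immse}) and the law of total variance,
\begin{equation}\label{total}
\Pi'-J_n(\xi;W')=\EE\big[\Cov(e^n\Pi'\Phi(X)\mid\cF_\tau,O)\mid\cF_\tau\big]\succeq\EE\big[\Cov(\zeta\mid\cF_{t_k},O)\mid\cF_\tau\big],
\end{equation}
where $\zeta=e^n\Pi'(\Phi(X)-\EE[\Phi(X)\mid\cF_{t_k}])$. By (\ref{leading}),
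$$\zeta=\Theta_0e^{t_k}(X-\bar X_{t_k})+O(e^{-\ell}).$$
Also by (\ref{leading}), $O=O_0+\mathsf e$, where $\mathsf e$ is a function of $(X,\omega)$ of size $O(e^{-\ell})$ and
$$O_0=\Pi'\big(e^n\Phi(z_k)+(I-\Theta_0\Theta_0^*)^{1/2}G'\big).$$
The vector $O_0$ is determined by $\cF_{t_k}$ and $G'$, so $\EE[\zeta\mid\cF_{t_k},O_0]=0$.

Given $(X,\omega)$, the vectors $O$ and $O_0$ are Gaussian on $W'^\perp$, with the same covariance, which is at least $\frac34\Pi'$. Their conditional laws are thus within $C|\mathsf e|$ in total variation. So for every $\cF_{t_k}$-measurable random function $\varphi:V\to V$ with $|\varphi|\le1$,
$$|\EE\langle\zeta,\varphi(O)\rangle|=|\EE\langle\zeta,\varphi(O)-\varphi(O_0)\rangle|\le C\,\EE|\zeta||\mathsf e|=o(1).$$
Hence $\EE[\zeta\mid\cF_{t_k},O]$ tends to zero in $L^1$. It is bounded in $L^4$, so it also tends to zero in $L^2$. The right side of (\ref{total}) therefore equals
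$$\EE[\zeta\zeta^*\mid\cF_\tau]+o(1)=\Theta_0\bar\sC\Theta_0^*+o(1),$$
which proves (\ref{claim}).

By Lemma \ref{fisher}, $J_n(Z+\xi;W')$ is dominated both by $J_n(\xi;W')$ and by $J'$. Pairing (\ref{claim}) with $J'=\Pi'J'\Pi'$, we get
$$(2M)^{-2}\tr(J'\Theta\bar\sC\Theta^*)\le\tr(J'-J'^2)+\tr\big(J'-J_n(Z+\xi;W')\big)+o(1).$$
Neither $W'$ nor the law of $\xi$ depends on $t_k$. Integrating first in $t_k$ and using (\ref{fb}), (\ref{fc}) and (\ref{increments}), we see that $\Av$ of the right side is at most $5\eta d+o(1)$. Together with (\ref{truncate}) this gives
\begin{equation}\label{step5}
\mathsf y\le20M^2\eta+C_{q,R}M^{-2}+o(1).
\end{equation}

\medskip\noindent\emph{Conclusion.}
Combining (\ref{step1}), (\ref{step2}), (\ref{step3}), (\ref{step3b}) and (\ref{step5}), we obtain
$$\kappa\varepsilon\le C\beta^{-2k}\big(q^{-1/2}+qR^{-1/4}+C_{q,R}M^{-2}+M^2\eta\big)+o(1).$$
Choose $q\ge q_0$, $R$, $M$ and $\eta$, in this order, so that each of the four terms contributes less than $\kappa\varepsilon/5$. None of these choices involves $d$, and $d_0$ is then supplied by Lemma \ref{matrices}. For large $\lambda$ we have a contradiction. This proves Proposition \ref{key}, and with it Theorem \ref{main}. \qed

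\section{Proofs of Theorems \ref{config} and \ref{falconer} and of Corollary \ref{unstable}}\label{consequences}

For $t>0$ put $Q_t(z)=t^{-p}(at^{p-2}|z|^2+F(z))$. Then $\|z\|_a\le t$ if and only if $|Q_t(z)|\le1$. The estimate (\ref{decay}) holds for the phase $Q_t(x-y)$, locally uniformly in $t>0$. It remains true with a polynomial amplitude, since a polynomial is a finite sum of products $f(x)g(y)$.

To prove Theorem \ref{config}, let $\lambda\in\R^m$ and $t\in(0,\infty)^m$, and consider
$$u(\lambda,t)=\int\exp\Big(i\sum_{jj'\in\Gamma}\lambda_{jj'}Q_{t_{jj'}}(x^j-x^{j'})\Big)\,d\mu_1(x^1)\cdots d\mu_n(x^n).$$
Choose an edge $jj'$ for which $|\lambda_{jj'}|$ is largest, and fix the other $n-2$ points. The remaining edges contribute a factor $f(x^j)g(x^{j'})$ of modulus one. Hence for $\gamma\in\{0,1\}^m$, locally uniformly in $t$,
$$|\partial_t^\gamma u(\lambda,t)|\lesssim(1+|\lambda|)^{-cd}\prod_{l=1}^m(1+|\lambda_l|)^{\gamma_l}.$$
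Since $cd>m$, Fourier inversion shows that the joint distribution function of $\vec\phi$ is
$$\pi^{-m}\int_{\R^m}u(\lambda,t)\prod_{l=1}^m\frac{\sin\lambda_l}{\lambda_l}\,d\lambda.$$
We may apply $\partial_{t_1}\cdots\partial_{t_m}$ under the integral sign, and the result is a continuous density.

The dimension bound follows as in \cite[Lemma 2.1]{EIT}. The regular measures on the sets $E_i$ belong to $\mathcal M_{\alpha d}$. Suppose that the level set contains $K$ points which are $\delta$-separated. The balls of radius $\delta/3$ about them are disjoint, have product measure $\gtrsim\delta^{s_1+\dots+s_n}$, and lie in $\{|\vec\phi-t|\lesssim\delta\}$. The last set has measure $\lesssim\delta^m$, so $K\lesssim\delta^{m-s_1-\dots-s_n}$. \qed

\medskip
We turn to Theorem \ref{falconer}. Choose $\mu\in\mathcal M_{\alpha d}$ supported on $E$. For each compact interval, the set of $x$ for which $\Delta_a^x(E)$ contains that interval is closed. So the exceptional set is Borel, and if its dimension exceeded $\alpha d$ it would carry some $\nu\in\mathcal M_{\alpha d}$. Put
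$$u_x(\lambda,t)=\int e^{i\lambda Q_t(x-y)}d\mu(y).$$
Taking the supremum over $f$ in (\ref{decay}), we get $\int|\partial_t^ju_x(\lambda,t)|\,d\nu(x)\lesssim(1+|\lambda|)^{j-cd}$ for $j\le2$. Since $cd>3$, the one-dimensional Sobolev inequality gives
$$\iint\sup_{t\in\mathcal I}\big(|u_x(\lambda,t)|+|\partial_tu_x(\lambda,t)|\big)\,d\lambda\,d\nu(x)<\infty$$
for every compact interval $\mathcal I\subset(0,\infty)$. Hence for $\nu$-almost every $x$ the function
$$t\mapsto\mu\{y:\|x-y\|_a\le t\}=\frac1\pi\int u_x(\lambda,t)\frac{\sin\lambda}\lambda\,d\lambda$$
is $C^1$ on $(0,\infty)$. It increases from $0$ to $1$, because $\mu$ has no atoms. Its derivative is therefore positive on some interval, and this interval lies in the closed set $\Delta_a^x(E)$. This contradicts the choice of $\nu$. \qed

\medskip
For Corollary \ref{unstable}, we may assume that $\varepsilon<1$. Take $\alpha=\varepsilon$ and an even $p>\max(2,1/\varepsilon)$. The norm $a^{-1/2}\|\cdot\|_a$ has unit ball $\{|z|^2+a^{-p/2}F(z)\le1\}$. By the implicit function theorem it converges to the Euclidean norm in $C^\infty(S^{d-1})$ as $a\to\infty$, and Theorem \ref{falconer} applies for every $a$. \qed

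\section{Sharpness of results}\label{sharpsection}

\subsection{Proof of Theorem \ref{sharp}}
Let $0<s<\frac dp$, and let $n_i$ be a rapidly increasing sequence of integers. Let $E_i$ be the set of points of $[0,1]^d$ all of whose coordinates are within $n_i^{-d/s}$ of $n_i^{-1}\Z$. Then $E=\bigcap_iE_i$ is a product of $d$ sets of dimension $s/d$ by \cite[Theorem 8.15]{Fbook}, so $\dim_{\mathcal H}(E)\ge s$.

Since $F$ has integer coefficients, $F(E-E)$ is a bounded set lying within $O(n_i^{-d/s})$ of $n_i^{-p}\Z$. Its measure is therefore $O(n_i^{p-d/s})$, which tends to zero. Taking $p$-th roots, we conclude that $\Delta_0(E)$ is a null set. \qed

\subsection{Sharpness of the method}
The same lattice shows that the exponent $k\alpha$ in Proposition \ref{key} cannot be increased. Take $n\approx\lambda^\alpha$, and let $E$ be the $\lambda^{-1}$-neighborhood of $n^{-1}\Z^d\cap[0,1]^d$. Then $\Phi(E)$ lies within $O(\lambda^{-1})$ of $n^{-k}$ times a fixed lattice in $V$. This gives a set $A$ which satisfies (\ref{doubling}) and has $|A|\approx\lambda^{k\alpha D}$.

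Some genericity of $F$ is needed in Theorem \ref{main}. For $F(z)=\sum z_i^p$ and measures on complementary coordinate subspaces, the phase splits and there is no decay. Our results thus say nothing about the $l^p$ norm itself. They also leave open whether $\frac{d+1}2$ is sharp in (\ref{incidence}) for the Euclidean norm when $d\ge4$. Finally, the removal lemma makes $d_0$ extremely large, and we do not know the true order of growth of the smallest Falconer exponent of a curved norm on $\R^d$, beyond the bound $o(d)$ proved here.

\end{document}
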